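\documentclass[a4paper, 11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsfonts}
\usepackage{geometry}
\usepackage{hyperref}

\title{The Unstable K-theory of Amalgamated Free Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
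\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{abstract}
We determine the weak homotopy type of the space of projections in the stabilization of any full amalgamated free product $A_1*_BA_2$ of unital C*-algebras. It is that of the space of unitaries over $B$ equipped with a logarithm over $A_1$ and a logarithm over $A_2$. When $B$ is finite dimensional this space is a two-sided bar construction, which describes the unitary groups of all matrix algebras over the free product in terms of the factors. We deduce that the unitary group of the full C*-algebra $C^*(\F_n)$ of a free group has the weak homotopy type of $\T\times\F_n$, and that $\F_n$ is the only discrete group whose full C*-algebra is isomorphic to $C^*(\F_n)$. We also compute the group of components of the unitary group of any free product of two purely infinite simple C*-algebras.
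\end{abstract}

\maketitle

\section{Introduction}

\noindent The K-theory of free products of C*-algebras was first computed by J. Cuntz \cite{Cu82}, for factors which retract onto the amalgam. Exact sequences in KK-theory were then obtained by E. Germain \cite{Ge97} and K. Thomsen \cite{Th03}, and by P. Fima and E. Germain \cite{FG15} whenever there are conditional expectations onto the amalgam. All these results are stable. The space $\cP(A)$ of projections in $A\ot\K$ is the disjoint union of the classifying spaces of the unitary groups of the finitely generated projective $A$-modules, and K-theory sees only its group completion. In particular it does not determine the homotopy groups of the unitary group of $A$, which are the subject of unstable K-theory \cite{Ri87,Th91}.

\medskip

\noindent For rings, the stable theory of free products is due to F. Waldhausen \cite{Wa78}. There is also an unstable theory, due to G. Bergman \cite{Be74}, who described the projective modules over a coproduct amalgamated over a semisimple ring. His proofs use normal forms of words, which are not available after completion. Two recent counterexamples show that full free products of C*-algebras do have exotic unstable behaviour. The algebra $\cO_\infty*\cO_\infty$ is not $K_1$-injective \cite{PI26}, which answers a question of \cite{BRR08}, and the two embeddings of the Jiang--Su algebra in its free square are not approximately unitarily equivalent \cite{Pa26}. The purpose of this paper is to compute the whole homotopy type of $\cP(A_1*_BA_2)$.

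\medskip

\noindent Section 2 fixes the notations. In Section 3 we replace projections by invertible sums $h_1+h_2$ of self-adjoint matrices over $A_1$ and $A_2$. This is a variant of the linearization of Higman \cite{Hi40} and Atiyah--Bott \cite{AB64}, arranged so that only negative squares are added and no unstable information is lost. We then show that the invertibility of $h_1+h_2$ is always witnessed by a Hermitian form over $B$, and that these forms make up a convex set. The idea of such a witness comes from quadratic separation in control theory \cite{IH98}, and it is found by a Hahn--Banach argument of the kind used in \cite{HM04}.

\medskip

\noindent The main theorem is proved in Section 4. Let $\cX$ be the space of pairs $(x_1,x_2)$ of positive contractions $x_k\in A_k\ot\K$ for which $e^{2\pi ix_1}$ and $e^{-2\pi ix_2}$ are one and the same unitary of the unitization of $B\ot\K$. This definition does not involve the free product. We show in Theorem \ref{ThmMain} that the map
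$$\gamma\,:\,\cX\longrightarrow\cP(A_1*_BA_2),\qquad\gamma(x_1,x_2)=\begin{pmatrix}\sin^2(\frac{\pi}{2}x_1)&\frac12\sin(\pi x_1)\\[2pt] \frac12\sin(\pi x_1)&\sin^2(\frac{\pi}{2}x_2)\end{pmatrix}$$
is a weak homotopy equivalence. There is no hypothesis on $B$, and no conditional expectation is needed. When $B$ is finite dimensional, $\cX$ is a bar construction in the sense of Segal \cite{Se74}, and the theorem becomes a homotopical version of Bergman's (Theorem \ref{ThmBar}):
$$\cP(A_1*_BA_2)\ \simeq\ \big|\,[n]\mapsto\cP(A_1)\times\cP(B)^n\times\cP(A_2)\,\big|.$$

\noindent Section 5 contains the applications. If $A_1$ and $A_2$ have no non-trivial projections, then the group $U/U_0$ of components of the unitary group of $A_1*_\C A_2$ is the free product of those of the factors. For the full C*-algebra of a free group we find that
$$\T\times\F_n\longrightarrow U(C^*(\F_n))$$
is a weak homotopy equivalence, so that every unitary is homotopic to exactly one word. This leads to a rigidity theorem (Theorem \ref{ThmRigid}): for any discrete group $G$,
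$$C^*(G)\cong C^*(\F_n)\quad\Longrightarrow\quad G\cong\F_n.$$
Such theorems are known for some classes of amenable groups, see for instance \cite{ER18}. To our knowledge the case of free groups was open. Our argument does not apply to the reduced C*-algebra. Finally, for purely infinite simple factors we show that $U/U_0\cong K_1(A_1*_\C A_2)*\Z$. This group is $\Z$ for $\cO_\infty*\cO_\infty$, which makes the result of \cite{PI26} exact, and it is $\F_2$ for $\cO_2*\cO_2$. We also show that the homotopy groups of $U_n(\cO_\infty*\cO_\infty)$ first differ from K-theory in degree $n^2-1$.

\section{Preliminaries}

\subsection{Notations and conventions} C*-algebras need not be separable, and all their subsets carry the norm topology. We write $x>0$ when $x$ is positive and invertible. For a unital C*-algebra $A$ we denote by $U(A)$ the unitary group, by $U_0(A)$ its identity component, and by $\cH(A)$ the set of invertible self-adjoint elements. We put $U_n(A)=U(M_n(A))$. Let $\K=\K(\ell^2)$, and let $e_n\in\K$ be the projection onto the first $n$ coordinates. We write $A^+$ for the unitization of $A\ot\K$ and $\sigma\,:\,M_d(A^+)\rightarrow M_d(\C)$ for the scalar part. An \textit{equivalence} of spaces is a weak homotopy equivalence. We will use three elementary facts.
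\begin{itemize}
\item[(F1)] If $g\circ f$ and $h\circ g$ are equivalences, then so are $f$, $g$ and $h$.
\item[(F2)] For unitaries $u,u'$ and $f$ in a compact subset of $C(\T)$, the norm $\Vert f(u)-f(u')\Vert$ tends to $0$ with $\Vert u-u'\Vert$, uniformly in $f$ and independently of the algebra.
\item[(F3)] If the spectra of two unitaries $u,u'$ lie in disjoint arcs, then $u-u'$ is invertible. Indeed a line separates the spectra, so ${\rm Re}(\mu(u-u'))>0$ for some $\mu\in\T$.
\end{itemize}

\subsection{Spaces of projections} Let $\cP(A)$ be the space of projections of $A\ot\K$. Conjugation by an isometry of $\ell^2$ is homotopic to the identity of $\K$. Hence the corner inclusion of $\K$ in $M_d\ot\K$ is homotopic to an isomorphism, and we use such an isomorphism to identify the projections of $M_d(A\ot\K)$ with $\cP(A)$.

The monoid $\pi_0\cP(A)$ is the Murray--von Neumann monoid $V(A)$. For $p\in\cP(A)$, the map $v\mapsto vv^*$ is a principal $U(p(A\ot\K)p)$-bundle from the contractible space $\{v\,:\,v^*v=p\}$ onto the component of $p$. In particular the component of $1\ot e_n$ is a classifying space $BU_n(A)$, naturally in $A$.

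We denote by $\cH^-(M_d(A^+))$ the set of $h\in\cH(M_d(A^+))$ with $\sigma(h)<0$. It deformation retracts onto the symmetries $2p-1$, where $p\in M_d(A\ot\K)$ is a projection, so it is homotopy equivalent to $\cP(A)$.

\subsection{The full amalgamated free product} A \textit{triple} $\bA=(A_1,B,A_2)$ consists of two unital C*-algebras $A_1,A_2$ with a common unital C*-subalgebra $B$. We write $A_f=A_1*_BA_2$ for the full amalgamated free product. The next lemma is proved by the argument of Blackadar \cite{Bl78}. It shows in particular that $A_1$ and $A_2$ embed in $A_f$.

\begin{lemma}\label{LemAmalg}
Let $H_k$ be a unital representation of $A_k$, for $k=1,2$, and let $K$ be a representation of $B$ which is a subrepresentation of both $H_1$ and $H_2$. Then there is a representation of $A_f$ which contains each $H_k$ as an $A_k$-subrepresentation, in such a way that the two copies of $K$ coincide.
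\end{lemma}

\begin{proof}
Since states extend, every unital representation of $B$ is contained in the restriction of a unital representation of $A_k$. Put $L_k^0=H_k\ominus K$. Choose inductively representations $L_k^{n+1}$ of $B$ such that the action of $B$ on $L_k^n\oplus L_k^{n+1}$ extends to $A_{3-k}$ if $n$ is even, and to $A_k$ if $n$ is odd. Then $A_1$ and $A_2$ both act on $K\oplus\bigoplus_{k,n}L_k^n$, and the actions agree on $B$.
\end{proof}

\noindent We can form the triples $M_d(\bA)$ and $\bA^+=(A_1^+,B^+,A_2^+)$. Their free products are $M_d(A_f)$ and $A_f^+$. To see this for $\bA^+$, take two representations which agree on $B^+$. The essential subspace of $1\ot\K$ reduces both. On this subspace they are amplifications of representations of $A_1$ and $A_2$ which agree on $B$, and on its complement they are scalar. We put $\widehat\bA=M_2(\bA^+)$ and $\widehat A_f=M_2(A_f^+)$.

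\subsection{Pairs of logarithms} Let $\cY_0(\bA)$ be the space of pairs $(x_1,x_2)$ with $x_k\in A_k$ and $0\leq x_k\leq1$, such that $e^{2\pi ix_1}$ and $e^{-2\pi ix_2}$ are equal to the same element $\omega\in B$. If $f$ is a continuous function on $[0,1]$ with $f(0)=f(1)$, we denote by $f[\omega]$ the image of a unitary $\omega$ under the function $e^{2\pi it}\mapsto f(t)$. On $\cY_0(\bA)$ we then have
\begin{equation}\label{EqMiddle}
f(x_1)=f(1-x_2)=f[\omega]\in B.
\end{equation}
For arbitrary positive contractions $x_k\in A_k$, put $c_k=\cos(\pi x_k)$, $s_k=\sin(\pi x_k)$ and
$$N(x_1,x_2)=\begin{pmatrix}-c_1&s_1^{1/2}s_2^{1/2}\\ s_2^{1/2}s_1^{1/2}&-c_2\end{pmatrix}\in M_2(A_f).$$

\begin{lemma}\label{LemN}
On $\cY_0(\bA)$ one has $N^2=1$. In general $\Vert N^2-1\Vert$ tends to $0$ with $\Vert e^{2\pi ix_1}-e^{-2\pi ix_2}\Vert$, independently of the triple.
\end{lemma}

\begin{proof}
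By (\ref{EqMiddle}) we have $s_1^{1/2}=s_2^{1/2}$ and $c_1s_1=-c_2s_2$ on $\cY_0(\bA)$, and these relations give $N^2=1$. In general they hold approximately, by (F2).
\end{proof}

\begin{definition}
The \textit{space of logarithms} $\cX$ of the triple $\bA$ is the set of $(x_1,x_2)\in\cY_0(\bA^+)$ with $x_k\in A_k\ot\K$. The \textit{gluing map} is $\gamma=\frac12(1+N)\,:\,\cX\rightarrow\cP(A_f)$.
\end{definition}

\noindent Note that $\cX$ is the union of the components of $\cY_0(\bA^+)$ on which $\sigma(N)<0$. If $p_k\in\cP(A_k)$, then $(p_1,p_2)\in\cX$ and $\gamma(p_1,p_2)=p_1\oplus p_2$.

\section{Linearization and separation}

\noindent Let $\cL(\bA)$ be the space of pairs $(h_1,h_2)$ of self-adjoint elements $h_k\in A_k$ such that $h_1+h_2$ is invertible in $A_f$, and put $\Sigma(h_1,h_2)=h_1+h_2$. We use two other systems of coordinates on this space. Write $h_k=-\cot(\pi x_k)$ with $0<x_k<1$, and put
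$$v_1=e^{2\pi ix_1}=(h_1-i)(h_1+i)^{-1},\qquad v_2=e^{-2\pi ix_2}=(h_2+i)(h_2-i)^{-1}.$$
For $\zeta\in\T$ we have
\begin{equation}\label{EqCayley}
(h_2-i)(v_1-\zeta v_2)(h_1+i)=(1-\zeta)(h_2h_1-1)-i(1+\zeta)(h_1+h_2).
\end{equation}
Taking $\zeta=1$, we see that $\cL(\bA)$ is the space of pairs of unitaries $v_k\in A_k$ such that $1-v_1$, $1-v_2$ and $v_1-v_2$ are invertible.

For $0<\eps\leq\pi$ let $I_\eps=\{e^{i\theta}\,:\,0<\theta<\eps\}$. We denote by $\cZ_\eps(\bA)$ the space of $(\omega,v_1,v_2)$, with $\omega\in U(B)$ and $v_k\in U(A_k)$, such that $1-v_1$ and $1-v_2$ are invertible and
$${\rm sp}(\omega^*v_1)\subset I_\eps,\qquad{\rm sp}(\omega^*v_2)\subset\{\bar z\,:\,z\in I_\eps\}.$$
By (F3), $v_1-v_2$ is then invertible. Finally, let $\cL^-\subset\cL(\widehat\bA)$ be the union of the components on which $\sigma(h_1+h_2)<0$. In this section we prove the following theorem.

\begin{theorem}\label{ThmPencil}
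For every triple $\bA$ the following holds.
\begin{enumerate}
\item The map $\Sigma\,:\,\cL^-\rightarrow\cH^-(\widehat A_f)$ is an equivalence.
\item For $0<\eps\leq\pi$, the map $\cZ_\eps(\bA)\rightarrow\cL(\bA)$ which forgets $\omega$ is an equivalence.
\end{enumerate}
\end{theorem}

\subsection{Linearization}

\begin{lemma}\label{LemLin}
Let $C$ be a C*-algebra generated by two unital subalgebras $C_1,C_2$. Let $g\in C$ be self-adjoint and $\delta>0$. There exist $n$ and self-adjoint matrices $\ell_k\in M_{1+n}(C_k)$ such that
$$\ell_1+\ell_2=\begin{pmatrix}a&c^*\\ c&-d\end{pmatrix},\quad\text{with }a\in C,\quad d>0\quad\text{and}\quad\Vert a+c^*d^{-1}c-g\Vert<\delta.$$
\end{lemma}

\begin{proof}
Approximating $(\Vert g\Vert-g)^{1/2}$, we may assume that $g=\kappa-q^*q$, where $\kappa$ is a scalar and $q$ lies in the algebra generated by $C_1$ and $C_2$. A sum of monomials is the product of a row of ones, some diagonal matrices and a column of ones. Hence $q=q_1\cdots q_r$, where each $q_j$ is a rectangular matrix over $C_1$ or over $C_2$. For $R>0$ consider the Hermitian form
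$$\kappa\,v^*v-y_0^*y_0-R\sum_{j=1}^r(y_{j-1}-q_jy_j)^*(y_{j-1}-q_jy_j),\qquad\text{where }y_r=v,$$
in the variable $v\in C$ and columns $y_0,\dots,y_{r-1}$ of the appropriate sizes. Each term has its coefficients in a single $C_k$, so the matrix of this form is a sum $\ell_1+\ell_2$.

Now keep $v$ and use the variables $z_j=y_{j-1}-q_jy_j$. This triangular change of variables affects neither the condition $d>0$ nor the Schur complement $a+c^*d^{-1}c$. We have $y_0=qv+wz$, where $w=(1,q_1,\dots,q_1\cdots q_{r-1})$, so the matrix becomes
$$\begin{pmatrix}\kappa-q^*q&-q^*w\\ -w^*q&-(R+w^*w)\end{pmatrix}.$$
Its Schur complement tends to $\kappa-q^*q$ as $R\rightarrow\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPencil}(1)]
Consider maps $h\,:\,D^m\rightarrow\cH^-(\widehat A_f)$ and $(h_1,h_2)\,:\,S^{m-1}\rightarrow\cL^-$ with $h=h_1+h_2$ on the sphere. We must deform them, keeping this relation, until $(h_1,h_2)$ extends to a lift of $h$.

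The linear maps $y\mapsto e_nye_n+\sigma(y)(1-e_n)$ converge to the identity uniformly on compact sets. After a linear homotopy, our functions therefore take their values in $M_{2n}(A_f)\oplus M_2(\C)(1-e_n)$. After a second one, the last summand is constant, equal to $-1$ for $h$ and to $-\frac12$ for $h_k$. We regard $h$ and $h_k$ as functions with values in $M_{2n}(A_f)$ and $M_{2n}(A_k)$, which we may enlarge by diagonal blocks equal to $-1$ and $-\frac12$.

Extend $h_k$ to a continuous self-adjoint function on the disc, and put $g=h-h_1-h_2$. Fix $\delta>0$ such that $2\delta\Vert h^{-1}\Vert<1$ on the disc. Since $g$ vanishes on the sphere, there is a continuous $f\,:\,D^m\rightarrow[0,1]$, vanishing on the sphere, with $\Vert(1-f^2)g\Vert<\delta$. Apply Lemma \ref{LemLin} to $g$, with $C_k=C(D^m,M_{2n}(A_k))$, and put
$$h_k'=(h_k\oplus0)+\diag(f,1)\,\ell_k\,\diag(f,1),\qquad\widetilde h=h_1+h_2+f^2(a+c^*d^{-1}c).$$
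Then $\Vert\widetilde h-h\Vert<2\delta$, the functions $\widetilde h$ and $h$ agree on the sphere, and
$$h_1'+h_2'=T^*\big(\widetilde h\oplus(-d)\big)T,\qquad\text{where }T=\begin{pmatrix}1&0\\ -fd^{-1}c&1\end{pmatrix}.$$
So $(h_1',h_2')$ maps the whole disc into $\cL^-$. Move $T$ to $1$, then $\widetilde h$ to $h$, then $d$ to $1$, along straight lines. This joins $h_1'+h_2'$ to $h\oplus(-1)$ through invertible elements. On the sphere only the last homotopy is not constant. There $h_k'$ is the direct sum of $h_k$ and the lower right corner of $\ell_k$, and we lift the homotopy by moving that corner linearly to $-\frac12$.
\end{proof}

\subsection{Separation} For a unitary $v$, let $\Lambda_v$ be the column $\binom1v$. We say that a self-adjoint $\Theta\in M_2(B)$ \textit{separates} $(v_1,v_2)\in\cL(\bA)$ if
$$\Lambda_{v_1}^*\Theta\Lambda_{v_1}>0\quad\text{and}\quad\Lambda_{v_2}^*\Theta\Lambda_{v_2}<0.$$
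The separating matrices form an open convex cone. Put $J=\diag(1,-1)$, so that $\Lambda_v^*J\Lambda_v=0$.

\begin{lemma}\label{LemSep}
Let $(v_1,v_2)\in\cL(\bA)$.
\begin{enumerate}
\item There exists a matrix $\Theta$ which separates $(v_1,v_2)$.
\item Every such $\Theta$ is invertible, and the matrices $-J\Theta^{-1}J$ and $\Theta+tJ$, for real $t$, also separate $(v_1,v_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$. Suppose not. Then the real vector space of pairs $(\Lambda_{v_1}^*\Theta\Lambda_{v_1},-\Lambda_{v_2}^*\Theta\Lambda_{v_2})$ misses the open cone of positive invertible elements of $A_1\oplus A_2$. By the Hahn--Banach theorem there are positive functionals $\varphi_k$ on $A_k$, not both zero, such that
$$\varphi_1(\Lambda_{v_1}^*\Theta\Lambda_{v_1})=\varphi_2(\Lambda_{v_2}^*\Theta\Lambda_{v_2})\quad\text{for all self-adjoint }\Theta\in M_2(B).$$
Let $(H_k,\xi_k)$ be their GNS representations. Taking $\Theta=(b,b')^*(b,b')$ we get
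$$\Vert b\xi_1+b'v_1\xi_1\Vert=\Vert b\xi_2+b'v_2\xi_2\Vert\quad\text{for all }b,b'\in B.$$
Thus $\xi_1$ and $\xi_2$ are both non-zero, and there is a $B$-linear unitary between the closures of $B\xi_k+Bv_k\xi_k$ which sends $\xi_1$ to $\xi_2$ and $v_1\xi_1$ to $v_2\xi_2$. Lemma \ref{LemAmalg} gives a representation of $A_f$ with a vector $\xi\neq0$ such that $v_1\xi=v_2\xi$. This contradicts the invertibility of $v_1-v_2$.

\smallskip

\noindent$(2)$. The assertion on $\Theta+tJ$ is clear. The matrix $G=(\Lambda_{v_1}\ \Lambda_{v_2})$ is invertible in $M_2(A_f)$, and
$$G^*\Theta G=\begin{pmatrix}a&c^*\\ c&-d\end{pmatrix},\qquad G^*JG=\begin{pmatrix}0&e\\ e^*&0\end{pmatrix},$$
where $a>0$, $d>0$ and $e=1-v_1^*v_2$ is invertible. The first matrix is invertible, and the diagonal entries of its inverse are $a'=(a+c^*d^{-1}c)^{-1}$ and $-d'=-(d+ca^{-1}c^*)^{-1}$. So $\Theta$ is invertible in $M_2(A_f)$, hence in $M_2(B)$. Moreover
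$$G^*(-J\Theta^{-1}J)G=-(G^*JG)(G^*\Theta G)^{-1}(G^*JG)$$
has diagonal entries $ed'e^*>0$ and $-e^*a'e<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPencil}(2)]
Let $\cC$ be the space of $(v_1,v_2,\Theta)$ such that $(v_1,v_2)\in\cL(\bA)$ and $\Theta$ separates $(v_1,v_2)$. By Lemma \ref{LemSep} and a partition of unity, the projection $\cC\rightarrow\cL(\bA)$ has a continuous section. Its fibres are convex, so it is a homotopy equivalence.

The self-adjoint unitaries which anticommute with $J$ are the matrices $\Theta_\omega=\left(\begin{smallmatrix}0&-i\omega^*\\ i\omega&0\end{smallmatrix}\right)$ with $\omega\in U(B)$, and $\Lambda_v^*\Theta_\omega\Lambda_v=2\,{\rm Im}(\omega^*v)$. Hence $\cZ_\pi(\bA)$ is the subspace of $\cC$ defined by $\Theta J\Theta=-J$ and $\Theta^2=1$. We show in three steps that the inclusion of $\cZ_\eps(\bA)$ in $\cC$ is an equivalence.

\medskip

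\noindent\textbf{Step 1.} \textit{$\cC$ deformation retracts onto the subspace $\cC'$ defined by $\Theta J\Theta=-J$.} Put $X=J\Theta$. By Lemma \ref{LemSep}, $X+t=J(\Theta+tJ)$ is invertible for all real $t$. As for the matrix sign function \cite{Ro80}, the norm convergent integral
$$S=-\frac1\pi\int_0^\infty\big((X+t)^{-1}+(X-t)^{-1}\big)\,dt$$
is the image of $X$ under the holomorphic function equal to $i$ on the upper half-plane and to $-i$ on the lower one. So $S^2=-1$, and $S=X$ if $X^2=-1$. Since $-J(X+t)^{-1}=-J(\Theta+tJ)^{-1}J$, Lemma \ref{LemSep} shows that $\Theta'=JS$ is an integral of separating matrices. Hence $\Theta'$ separates $(v_1,v_2)$. It depends continuously on $\Theta$, it satisfies $\Theta'J\Theta'=-J$, and it equals $\Theta$ on $\cC'$. We join $\Theta$ to $\Theta'$ by a segment.

\medskip

\noindent\textbf{Step 2.} \textit{$\cC'$ deformation retracts onto $\cZ_\pi(\bA)$.} Let $g=\left(\begin{smallmatrix}a&b\\ c&d\end{smallmatrix}\right)\in GL_2(B)$ satisfy $g^*Jg=J$. Then also $gJg^*=J$. These relations show that $a$ and $d$ are invertible, with $\Vert a^{-1}b\Vert<1$ and $\Vert d^{-1}c\Vert<1$. So for every unitary $v\in A_k$ the element $g\cdot v=(c+dv)(a+bv)^{-1}$ is a unitary of $A_k$, and $g\Lambda_v=\Lambda_{g\cdot v}(a+bv)$. This action preserves the invertibility of a difference $v-v'$, which is equivalent to that of $(\Lambda_v\ \Lambda_{v'})$. Therefore, if $g\cdot1=1$, the map
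$$(v_1,v_2,\Theta)\mapsto\big(g\cdot v_1,\ g\cdot v_2,\ (g^{-1})^*\Theta g^{-1}\big)$$
preserves $\cC'$.

On $\cC'$ we have $J\Theta J=-\Theta^{-1}$. Hence $J|\Theta|^sJ=|\Theta|^{-s}$, and $|\Theta|^{s/2}J|\Theta|^{s/2}=J$. For $s\in[0,1]$ we apply the above map with
$$g_s=k_s|\Theta|^{s/2},\qquad\text{where }k_s=\diag\big(1,(|\Theta|^{s/2}\cdot1)^*\big).$$
It replaces $\Theta$ by $k_s\Theta|\Theta|^{-s}k_s^*$, which is unitary for $s=1$. We have $g_0=1$, and $g_s=1$ for all $s$ if $\Theta^2=1$.

\medskip

\noindent\textbf{Step 3.} \textit{The inclusion $\cZ_\eps(\bA)\subset\cZ_\pi(\bA)$ is an equivalence.} In the coordinates $w=\omega^*$ and $u_k=\omega^*v_k$, the invertibility of $1-v_k$ is that of $w-u_k$. For $0\leq t<1$ apply the function $m_t(z)=(z+t)/(1+tz)$ to $w$, $u_1$ and $u_2$. Since
$$m_t(w)-m_t(u_k)=(1-t^2)(1+tw)^{-1}(w-u_k)(1+tu_k)^{-1},$$
and $m_t$ moves the points of each open half circle towards $1$, this homotopy preserves both spaces. It carries any compact subset of $\cZ_\pi(\bA)$ into $\cZ_\eps(\bA)$ when $t$ is close to $1$.
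\end{proof}

\section{The homotopy type of the space of projections}

\begin{theorem}\label{ThmMain}
For every triple $(A_1,B,A_2)$, the gluing map $\gamma\,:\,\cX\rightarrow\cP(A_1*_BA_2)$ is a weak homotopy equivalence.
\end{theorem}

\noindent A point of $\cZ_\eps(\bA)$ is a unitary of $B$ with two approximate logarithms. We first make these logarithms exact, and check that they glue to the expected projection. We then show that, after one stabilization, every exact pair arises in this way up to homotopy.

\subsection{Approximate logarithms} Let $\cY_\eps(\bA)$ be the space of $(\omega,x_1,x_2)$, with $\omega\in U(B)$, $x_k\in A_k$ and $0\leq x_k\leq1$, such that
$$\Vert e^{2\pi ix_1}-\omega\Vert<\eps\quad\text{and}\quad\Vert e^{-2\pi ix_2}-\omega\Vert<\eps.$$
It contains $\cY_0(\bA)$. Using the coordinates $x_k$ of Section 3, it also contains $\cZ_\eps(\bA)$.

\begin{lemma}\label{LemExact}
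There is $\eps\in\,]0,1[$ such that, for every triple, $N$ is invertible on $\cY_\eps(\bA)$ and there is a continuous map $r\,:\,\cY_\eps(\bA)\rightarrow\cY_0(\bA)$ with the following properties.
\begin{enumerate}
\item The restriction of $r$ to $\cY_0(\bA)$ is homotopic to the identity.
\item $N\circ r$ and $N$ are homotopic as maps to $\cH(M_2(A_f))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a continuous $\psi\,:\,[0,1]\rightarrow[0,1]$ with $\psi(0)=\psi(1)=1$ and $\psi=0$ on $[\frac14,\frac34]$, and let $\lambda(t)=t(1-\psi(t)^2)$. For a positive contraction $x$ and a unitary $\omega$ with $\Vert e^{2\pi ix}-\omega\Vert<\eps$, put
$$y=\psi[\omega]\,x\,\psi[\omega]+\lambda[\omega].$$
Then $0\leq y\leq1$, and $y=x$ if $\omega=e^{2\pi ix}$. By (F2), both $\Vert y-x\Vert$ and $\Vert e^{2\pi iy}-\omega\Vert$ tend to $0$ with $\eps$, uniformly.

In a faithful representation, let $e$ be the spectral projection of $\omega$ for the arc $\{e^{2\pi it}\,:\,\frac14\leq t\leq\frac34\}$. Then $ye=\lambda[\omega]e$. So $e$ commutes with $y$, and $e^{2\pi iy}=\omega$ on the range of $e$. On the range of $1-e$, the spectrum of $y$ lies in $[0,\frac13]\cup[\frac23,1]$ if $\eps$ is small. Let $F$ be the continuous function equal to $0$ on $[0,\frac13]$, equal to $1$ on $[\frac23,1]$, and affine in between. Checking on the ranges of $e$ and $1-e$, we find
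$$e^{2\pi iF(y)}=(e^{2\pi iF})[\omega].$$
Apply this construction to $(x_1,\omega)$ and to $(x_2,\omega^*)$, to get $y_1$ and $y_2$. Since $F(1-t)=1-F(t)$, the pair $r(\omega,x_1,x_2)=(F(y_1),F(y_2))$ lies in $\cY_0(\bA)$.

Let $F_s(t)=(1-s)t+sF(t)$. On $\cY_0(\bA)$ we have $y_k=x_k$, and $(F_s(x_1),F_s(x_2))$ is the homotopy required in $(1)$. In general, join $x_k$ to $y_k$ by a segment and then follow $F_s(y_k)$. By (F2), the defect $\Vert e^{2\pi ix_1}-e^{-2\pi ix_2}\Vert$ tends to $0$ with $\eps$, uniformly along this path. By Lemma \ref{LemN}, $N$ stays invertible when $\eps$ is small. This proves $(2)$.
\end{proof}

\noindent We fix such an $\eps$ from now on.

\begin{lemma}\label{LemIndex}
The maps $N$ and $\Sigma\oplus(-1)$, from $\cZ_\eps(\bA)$ to $\cH(M_2(A_f))$, are homotopic.
\end{lemma}

\begin{proof}
For $\lambda\geq0$ put $\mu=\sqrt{1+\lambda^2}$ and
$$M_\lambda=\begin{pmatrix}h_1-\lambda&\mu\\ \mu&h_2-\lambda\end{pmatrix}.$$
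On $\cZ_\eps(\bA)$ we have $s_k>0$, and $N=\Delta M_0\Delta$ with $\Delta=\diag(s_1^{1/2},s_2^{1/2})>0$. So $N$ is homotopic to $M_0$.

The matrix $M_\lambda$ is invertible if and only if
$$\mu^2-(h_2-\lambda)(h_1-\lambda)=1-h_2h_1+\lambda(h_1+h_2)$$
is invertible. Write $\lambda=\cot(\theta/2)$ with $0<\theta\leq\pi$, and put $\zeta=e^{-i\theta}$. Then $\lambda=i(1+\zeta)/(1-\zeta)$, so by (\ref{EqCayley}) the condition is that $v_1-\zeta v_2$ be invertible. This holds by (F3), because the spectra of $\omega^*v_1$ and $\zeta\omega^*v_2$ have arguments in $]0,\eps[$ and in $]-\pi-\eps,0[$ respectively.

Finally let $O=\frac1{\sqrt2}\left(\begin{smallmatrix}1&-1\\ 1&1\end{smallmatrix}\right)$ and $\Delta_\lambda=\diag(\sqrt2,(1+2\lambda)^{-1/2})$. We have
$$O^*M_\lambda O=\frac12\begin{pmatrix}h_1+h_2+2(\mu-\lambda)&h_2-h_1\\ h_2-h_1&h_1+h_2-2(\mu+\lambda)\end{pmatrix}.$$
Hence $\Delta_\lambda O^*M_\lambda O\Delta_\lambda$ tends to $(h_1+h_2)\oplus(-1)$ as $\lambda\rightarrow\infty$, locally uniformly in $(h_1,h_2)$. As $O\Delta_0$ is connected to $1$ in $GL_2(\C)$, this completes the homotopy.
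\end{proof}

\begin{lemma}\label{LemIota}
There is a continuous map $\iota\,:\,\cY_0(\bA)\rightarrow\cZ_\eps(M_2(\bA))$ which is homotopic, as a map to $\cY_\eps(M_2(\bA))$, to the corner inclusion $(x_1,x_2)\mapsto(x_1\oplus0,x_2\oplus0)$.
\end{lemma}

\begin{proof}
Let $0<\delta<\eps/4\pi$. For $t\in[0,1]$, let $V(t)$ be the rotation of angle $\pi t/2$, and put $a(t)=\delta+(1-2\delta)t$ and $b(t)=\delta(2t-1)$. Define three functions with values in $M_2(\C)$ by
\begin{align*}
W&=V\diag\big(e^{2\pi ia},\,e^{2\pi ib}\big)V^*,\\
\Phi_1&=V\diag\big(a+\tfrac\delta2,\ b+2\delta\big)V^*,\\
\Phi_2&=V\diag\big(1-a+\tfrac\delta2,\ -b+2\delta\big)V^*.
\end{align*}
We have $0<\Phi_k<1$. The eigenvalues of $W^*e^{2\pi i\Phi_1}$ are $e^{\pi i\delta}$ and $e^{4\pi i\delta}$, and those of $W^*e^{-2\pi i\Phi_2}$ are their conjugates. Since $V(1)$ exchanges the two axes, $W(0)=W(1)$. So by (\ref{EqMiddle}), $W(x_1)=W(1-x_2)$ belongs to $M_2(B)$, and we can define
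$$\iota(x_1,x_2)=\big(W(x_1),\ \Phi_1(x_1),\ \Phi_2(1-x_2)\big).$$
Letting $\delta$ decrease to $0$ gives a homotopy in $\cY_\eps(M_2(\bA))$. For $\delta=0$ we have $W=V\diag(e^{2\pi it},1)V^*$, which equals $1$ at $t=0$ and $t=1$ whatever $V$ is. We may therefore replace $V(t)$ by $V(st)$ and let $s$ decrease to $0$. This ends at the corner inclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Let $\cZ^-\subset\cZ_\eps(\widehat\bA)$ be the inverse image of $\cL^-$. Let $\cX_2\subset\cY_0(\widehat\bA)$ be the union of the components on which $\sigma(N)<0$. It is the space $\cX$ with $M_2\ot\K$ in place of $\K$, so the corner inclusion $\cX\rightarrow\cX_2$ is a homotopy equivalence.

By Lemmas \ref{LemExact} and \ref{LemIndex}, $N\circ r$ is homotopic to $\Sigma\oplus(-1)$ on $\cZ_\eps(\widehat\bA)$. In particular $\cZ^-$ is exactly the set of points of $\cZ_\eps(\widehat\bA)$ which $r$ sends to $\cX_2$. By Lemmas \ref{LemExact} and \ref{LemIota}, $r\circ\iota$ is homotopic to the corner inclusion on $\cY_0(\bA^+)$. We thus have maps
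$$\cX\overset{\iota}{\longrightarrow}\cZ^-\overset{r}{\longrightarrow}\cX_2\overset{N}{\longrightarrow}\cH^-(M_2(\widehat A_f)).$$
The composition $r\circ\iota$ is an equivalence. So is $N\circ r$, by Theorem \ref{ThmPencil} and because $h\mapsto h\oplus(-1)$ is an equivalence from $\cH^-(\widehat A_f)$ to $\cH^-(M_2(\widehat A_f))$. By (F1), the last map $N=2\gamma-1$ is an equivalence, and this is the theorem.
\end{proof}

\begin{corollary}
Let $\pi\,:\,A_f\rightarrow C$ be a unital $*$-homomorphism which is injective on $A_1$ and on $A_2$. Then $\ker(\pi)\ot\K$ contains no non-zero projection. In particular $A_f$ is stably finite as soon as $C$ is.
\end{corollary}

\begin{proof}
A projection of $\ker(\pi)\ot\K$ is equivalent to some $\gamma(x_1,x_2)$. The diagonal entries of this matrix lie in the kernel, so $x_1=x_2=0$. Apply this to $1-s s^*$, where $s$ is an isometry of $M_n(A_f)$, to get the last assertion.
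\end{proof}

\begin{remark}
By Theorem \ref{ThmMain}, the class of $e^{2\pi ix_1}$ in $K_1(B)$ depends only on the class of $\gamma(x_1,x_2)$ in $V(A_f)$. It is non-zero for $B=C(\T)\subset A_k=C([0,1])$, $x_1=t$ and $x_2=1-t$. So in general a projection need not be equivalent to a sum $p_1\oplus p_2$ with $p_k\in\cP(A_k)$.
\end{remark}

\subsection{Finite dimensional amalgams} Let $X_n$ be the space of tuples $(p_1,q_1,\dots,q_n,p_2)$, where the $q_j\in\cP(B)$ are mutually orthogonal and $p_k\in\cP(A_k)$ is orthogonal to every $q_j$. These spaces form a simplicial space $X_\bullet$, in which the faces add two adjacent entries and the degeneracies insert a zero.

The inclusion
\begin{equation}\label{EqSegal}
X_n\longrightarrow\cP(A_1)\times\cP(B)^n\times\cP(A_2)
\end{equation}
is a homotopy equivalence. Indeed, choose isometries $S,S_0,\dots,S_{n+1}$ of $\ell^2$ with orthogonal ranges. Conjugating the $j$-th entry by $S_j$ maps the product into $X_n$. This map is homotopic to the identity: follow $\cos(\theta)S+\sin(\theta)S_j$, and then a strongly continuous path of isometries from $S$ to $1$. Both homotopies preserve $X_n$.

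Thus $X_\bullet$ is a model for the two-sided bar construction of $\cP(A_1)$ and $\cP(A_2)$ over $\cP(B)$. Its degeneracies are inclusions of unions of components. So levelwise equivalences between the simplicial spaces used below induce equivalences of realizations \cite[Appendix A]{Se74}.

\begin{theorem}\label{ThmBar}
Suppose that $B$ is finite dimensional, and write $\Delta^n=\{1\geq t_1\geq\dots\geq t_n\geq0\}$. The formula
$$x_1=p_1+\sum_jt_jq_j,\qquad x_2=p_2+\sum_j(1-t_j)q_j$$
defines a homeomorphism $|X_\bullet|\rightarrow\cX$. Hence $|X_\bullet|$ is weakly homotopy equivalent to $\cP(A_1*_BA_2)$.
\end{theorem}

\begin{proof}
The formula is compatible with faces and degeneracies, so it defines a continuous map. Let $(x_1,x_2)\in\cX$ and $\omega=e^{2\pi ix_1}$. As $B\ot\K$ is an algebra of compact operators, the points of ${\rm sp}(\omega)\setminus\{1\}$ are isolated. For $0<t<1$, let $q_t\in\cP(B)$ be the spectral projection of $\omega$ at $e^{2\pi it}$. By (\ref{EqMiddle}), it is also the spectral projection of $x_1$ at $t$ and of $x_2$ at $1-t$. Every finite sum $q$ of distinct $q_t$ therefore satisfies $(x_1+x_2)q=q$, and
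\begin{equation}\label{EqTail}
\Vert(1-e_m)q\Vert\leq\Vert(1-e_m)(x_1+x_2)\Vert\quad\text{for all }m.
\end{equation}
When the right hand side is less than $1$, the rank of $q$ is at most that of $1\ot e_m$. So only finitely many $q_t$ are non-zero. It follows that $(x_1,x_2)$ comes from exactly one interior point of a non-degenerate simplex, and our map is bijective.

Let $C\subset\cX$ be compact. The right hand side of (\ref{EqTail}) tends to $0$ uniformly on $C$. Hence the number of non-zero $q_t$ is bounded on $C$ by some $n_0$, and all these projections lie in a compact set $Q\subset\cP(B)$. Consider the points of $X_n\times\Delta^n$, for $n\leq n_0$, which have all $q_j$ in $Q$ and have their image in $C$. They form a compact set, since $p_k$ is a continuous function of $x_k$, the $q_j$ and the $t_j$. This set maps onto $C$. So the inverse of our bijection is continuous on $C$. As $\cX$ is metrizable, the inverse is continuous.
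\end{proof}

\noindent In particular $V(A_f)=\pi_0|X_\bullet|$ is the quotient of the monoid $V(A_1)\times V(A_2)$ by the relations
\begin{equation}\label{EqV}
(a_1+b,a_2)\sim(a_1,b+a_2)\quad\text{for }b\in V(B),
\end{equation}
as in Bergman's theorem for rings. The applications below depend on the higher homotopy groups.

\section{Unitary groups of free products}

\noindent In this section $B=\C$, and we identify $\cX$ with $|X_\bullet|$.

\subsection{Projectionless algebras and free groups} We call a unital C*-algebra \textit{projectionless} if its only projections are $0$ and $1$.

\begin{theorem}\label{ThmVK}
If $A_1$ and $A_2$ are projectionless, then so is $A_f$, and $BU(A_f)$ is the homotopy pushout of
$$BU(A_1)\longleftarrow B\T\longrightarrow BU(A_2).$$
In particular $U(A_f)/U_0(A_f)$ is the free product of the groups $U(A_k)/U_0(A_k)$.
\end{theorem}

\begin{proof}
By hypothesis, $[1]$ is not the sum of two non-zero elements of $V(A_k)$. Consider the tuples in $X_\bullet$ which have exactly one non-zero entry, this entry being equivalent to $1$ in its own algebra. They form a simplicial subspace, which is a union of components in each degree. By the first remark, a tuple belongs to it as soon as one of its faces does. Its realization is therefore a union of components of $\cX$.

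The non-degenerate simplices of this subspace are the components of $1$ in $\cP(A_1)$ and $\cP(A_2)$, in degree $0$, and the component of $1$ in $\cP(\C)$, in degree $1$. So its realization is the double mapping cylinder of $BU(A_1)\leftarrow B\T\rightarrow BU(A_2)$, which is connected. On the two ends, $\gamma$ is the inclusion of $\cP(A_k)$ in the $k$-th corner, and along the cylinder it is the rotation between the two corners. Theorem \ref{ThmMain} now gives the homotopy pushout. Since $B\T$ is simply connected, the last assertion follows from van Kampen's theorem.

Finally, the only representatives of $[1]\in V(A_f)$ in (\ref{EqV}) are $([1],0)$ and $(0,[1])$. So $[1]$ is not the sum of two non-zero classes, and $A_f$ is projectionless.
\end{proof}

\begin{corollary}\label{CorFree}
For $1\leq n<\infty$, the inclusion $\T\times\F_n\rightarrow U(C^*(\F_n))$ is a weak homotopy equivalence. In particular,
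$$U(C^*(\F_n))/U_0(C^*(\F_n))=\F_n,$$
and every unital $*$-homomorphism $C^*(\F_m)\rightarrow C^*(\F_n)$ is homotopic to the map induced by a unique group homomorphism $\F_m\rightarrow\F_n$.
\end{corollary}

\begin{proof}
For $n=1$ the algebra is $C(\T)$, which is projectionless, and the result is classical. We argue by induction, using $C^*(\F_n)=C^*(\F_{n-1})*_\C C^*(\Z)$. The space $B(\T\times\F_n)$ is the homotopy pushout of
$$B(\T\times\F_{n-1})\longleftarrow B\T\longrightarrow B(\T\times\Z).$$
This square maps to the homotopy pushout square of Theorem \ref{ThmVK}, by equivalences on three corners. Hence the map is also an equivalence on the fourth. For the last assertion, note that a unital $*$-homomorphism on $C^*(\F_m)$ is the same as an $m$-tuple of unitaries.
\end{proof}

\begin{remark}
The reduced algebra $C^*_r(\F_n)$ has stable rank one \cite{DHR97}, so its group $U/U_0$ is $K_1(C_r^*(\F_n))=\Z^n$ \cite{Ri87}. The KK-equivalence $C^*(\F_n)\rightarrow C^*_r(\F_n)$ thus acts on $U/U_0$ as the abelianization map.
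\end{remark}

\begin{theorem}\label{ThmRigid}
Let $G$ be a discrete group and $1\leq n<\infty$. If $C^*(G)$ is isomorphic to $C^*(\F_n)$, or only stably isomorphic to it, then $G\cong\F_n$.
\end{theorem}

\begin{proof}
By (\ref{EqV}) and induction on $n$, the monoid $V(C^*(\F_n))$ is generated by $[1]$. A stable isomorphism therefore gives $C^*(G)\cong M_d(C^*(\F_n))$ for some $d$, and $d=1$ because $C^*(G)$ has a character. So let $\alpha\,:\,C^*(G)\rightarrow C^*(\F_n)$ be an isomorphism. By Corollary \ref{CorFree}, taking the component of the unitary $\alpha(g)$ defines a group homomorphism
$$\phi\,:\,G\longrightarrow\F_n.$$

\noindent\textbf{Claim 1.} \textit{The group $\phi(G)$ is free of rank $n$.}

\smallskip

\noindent The map $\alpha$ induces an isomorphism between the largest commutative quotients, which are $C^*(G_{ab})$ and $C(\T^n)$. So the dual group $Y$ of $G_{ab}$ is connected. For a compact connected abelian group, every continuous map to $\T$ is homotopic to a unique character \cite{vK37}. Thus $G_{ab}=U(C(Y))/U_0(C(Y))$, and $\phi$ induces an isomorphism $G_{ab}\rightarrow\Z^n$. This isomorphism factors through the surjection $G_{ab}\rightarrow\phi(G)_{ab}$, so $\phi(G)_{ab}\cong\Z^n$. Since a subgroup of a free group is free, the claim follows.

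\medskip

\noindent\textbf{Claim 2.} \textit{Every surjective $*$-endomorphism $\beta$ of $C^*(\F_n)$ is injective.}

\smallskip

\noindent The unital representations of $C^*(\F_n)$ on $\C^d$ form the compact connected manifold $U(d)^n$. The self-map $\rho\mapsto\rho\circ\beta$ of this manifold is continuous and injective. By invariance of domain it is surjective. So every finite dimensional representation vanishes on $\ker(\beta)$. These representations separate the points of $C^*(\F_n)$ by Choi's theorem \cite{Ch80}, hence $\ker(\beta)=0$.

\medskip

\noindent\textit{End of the proof.} By Claim 1, the composition
$$C^*(\F_n)\overset{\alpha^{-1}}{\longrightarrow}C^*(G)\overset{\phi}{\longrightarrow}C^*(\phi(G))\cong C^*(\F_n)$$
is a surjective endomorphism. By Claim 2 it is injective. Hence $\phi$ is injective, and $G\cong\phi(G)\cong\F_n$.
\end{proof}

\subsection{Purely infinite algebras} Let $\cP_\infty(A)$ be the mapping telescope of the self-map $p\mapsto1\oplus p$ of $\cP(A)$. This is the K-theory space of $A$: its set of components is $K_0(A)$, and its $j$-th homotopy group is $K_j(A)$ at every base point.

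If $A$ is unital, simple and purely infinite, then $V(A)\setminus\{0\}$ is the group $K_0(A)$ \cite{Cu81}, and the natural maps $\pi_j(U(A))\rightarrow K_{j+1}(A)$ are bijective \cite{Zh01}. Applying the second fact to the corners of $A\ot\K$, we see that $p\mapsto1\oplus p$ is a self-equivalence of $\cP(A)\setminus\{0\}$.

For $m\geq1$, let $E_m$ be the space of pairs $(q,x)$, where $q\in\K$ is a projection of rank $m$ and $0\leq x\leq q$. It is a bundle of closed discs of dimension $m^2$ over $BU(m)$. Its boundary sphere bundle $\partial E_m$ is defined by the condition that $\Vert x\Vert=1$ or $\Vert q-x\Vert=1$.

\begin{theorem}\label{ThmPI}
Let $A_1$ and $A_2$ be simple and purely infinite. Up to weak homotopy equivalence, $\cP(A_f)\setminus\{0\}$ is obtained from $\cP_\infty(A_f)$ by attaching, for each $m\geq1$, the disc bundle $E_m$ along $\partial E_m$ to the component of $m[1]$.
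\end{theorem}

\begin{proof}
Let $\cX^k\subset\cX$ be the realization of the simplicial subspace defined by $p_k\neq0$. Equivalently, $\cX^k$ is defined by $\Vert x_k\Vert=1$. Put $\cX^{12}=\cX^1\cap\cX^2$ and $\cX'=\cX^1\cup\cX^2$.

The tuples with $p_1=p_2=0$ are sorted by the rank $m$ of $\sum_jq_j$. For $m\geq1$, consider the simplicial space of all tuples of mutually orthogonal scalar projections of total rank $m$. Its realization is $E_m$, embedded in $\cX$ by $(q,x)\mapsto(x,q-x)$. The subspace where the first or last entry is non-zero is a union of components in each degree, and its realization is $\partial E_m$. Since realization preserves pushouts, $\cX\setminus\{(0,0)\}$ is obtained from $\cX'$ by attaching the $E_m$ along the $\partial E_m$.

It remains to show that the map $\cX'\rightarrow\cP_\infty(A_f)$ induced by $\gamma$ is an equivalence. Identify $\C\oplus\ell^2$ with $\ell^2$, and for $t\in[0,1]$ put
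$$T_t(x_1,x_2)=\big(t\oplus x_1,\ (1-t)\oplus x_2\big).$$
This homotopy preserves $\cX^1$ and $\cX^2$. The map $T_1$ is simplicial. By (\ref{EqSegal}) and the facts recalled above, it is an equivalence in each degree on the subspaces which define $\cX^1$ and $\cX^{12}$. So $T_1$, and hence $T_0$, is a self-equivalence of $\cX^1$ and of $\cX^{12}$. Moreover $T_0(\cX^1)\subset\cX^{12}$. Applying (F1) to
$$\cX^{12}\subset\cX^1\overset{T_0}{\longrightarrow}\cX^{12}\subset\cX^1,$$
we find that the inclusion $\cX^{12}\subset\cX^1$ is an equivalence. By symmetry, so is $\cX^{12}\subset\cX^2$. These inclusions are cofibrations, since they come from inclusions of unions of components. Therefore $\cX^{12}\subset\cX'$ is an equivalence, and $T_1$ is a self-equivalence of $\cX'$.

As $T_1(\cX)\subset\cX'$, it follows that $\cX'$ maps by an equivalence to the telescope of $T_1$ on $\cX$. This telescope is equivalent to $\cP_\infty(A_f)$ by Theorem \ref{ThmMain}, because $\gamma\circ T_1$ is homotopic to $1\oplus\gamma$.
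\end{proof}

\begin{corollary}
Let $A_1$ and $A_2$ be unital, simple and purely infinite, and let $A_f=A_1*_\C A_2$.
\begin{enumerate}
\item $U(A_f)/U_0(A_f)\cong K_1(A_f)*\Z$. This group is $\Z$ for $\cO_\infty*\cO_\infty$ and $\F_2$ for $\cO_2*\cO_2$.
\item If $A_1=A_2=\cO_\infty$, then the map $\pi_j(U_n(A_f))\rightarrow K_{j+1}(A_f)$ is bijective for $j<n^2-1$. For $j=n^2-1$ it is surjective with kernel $\Z$.
\end{enumerate}
\end{corollary}

\begin{proof}
$(1)$. The group in question is the fundamental group of the component of $1$ in $\cP(A_f)$. The pair $(E_m,\partial E_m)$ is $(m^2-1)$-connected, so the bundles with $m\geq2$ do not change fundamental groups. The space $E_1=B\T\times[0,1]$ is attached by both ends to the component of $[1]$. Since $B\T$ is simply connected, this adds a free factor $\Z$. The exact sequence of \cite{Ge97,FG15} gives $K_1(\cO_\infty*\cO_\infty)=0$ and $K_1(\cO_2*\cO_2)=\Z$.

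\smallskip

\noindent$(2)$.  The same exact sequence shows that $K_0(A_f)=\Z$, generated by $[1]$. The case $n=1$ is contained in $(1)$, so let $n\geq2$. The component $Y$ of $n[1]$ in $\cP_\infty(A_f)$ is simply connected, and $BU_n(A_f)\simeq Y\cup E_n$. By the proof of Theorem \ref{ThmPI}, the stabilization map $Y\cup E_n\rightarrow Y$ is left inverse to the inclusion, up to homotopy. So it is surjective on $\pi_{j+1}$, with kernel $\pi_{j+1}(Y\cup E_n,Y)$. By the Hurewicz theorem, excision and the Thom isomorphism, this group is $0$ for $j+1<n^2$, and it is $H_{n^2}(E_n,\partial E_n)=\Z$ for $j+1=n^2$.
\end{proof}

\end{document}
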